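\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sP}{\mathsf{P}}

\title{Nonlinear Stability of Toroidal Equilibria with\\ Magnetic Shear in Non-resistive MHD Fluids}
\author{Claude}
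\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the strict energy principle implies nonlinear asymptotic stability of a toroidal plasma. The plasma is an incompressible, viscous, non-resistive MHD fluid in a solid torus. The equilibrium has nested flux surfaces, non-vanishing magnetic shear, and a magnetic axis whose rotational transform is Diophantine. It need not have any Euclidean symmetry, and its current need not be small. If the discriminant of the energy principle satisfies $\Xi<1$, then every small, smooth, dynamically accessible perturbation generates a global smooth solution. The magnetic field returns to equilibrium at the rate $t^{-7/8}$ in $L^2$, and the current density converges uniformly. Thus no current sheet forms, although the resonant surfaces are dense. If $\Xi>1$, the conclusion fails. We also verify the hypotheses for a family of axisymmetric tori with non-constant pressure.
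\end{abstract}

\section{Introduction}\label{sec:1}

A plasma confined by a curved magnetic field behaves much like a heavy fluid resting on a light one. The curvature of the field lines acts as gravity, and an interchange of flux tubes may release potential energy. Kruskal and Schwarzschild \cite{KS} studied both the Rayleigh--Taylor (RT) instability of a magnetically supported plasma and the instability of a plasma column. The general linear criterion is the energy principle of Bernstein, Frieman, Kruskal and Kulsrud \cite{BFKK}. Suydam \cite{Su}, Newcomb \cite{Ne} and Mercier \cite{Me} used it to show that interchanges can be inhibited by \emph{magnetic shear}, that is, by a change in the direction of the field from one flux surface to the next. The energy principle has since been the basic stability test for tokamaks and stellarators. All these results concern the linearized equations.

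We next recall the nonlinear results for viscous non-resistive fluids that are closest to ours. Tan and Wang \cite{TW} proved the stability of a uniform field transversal to a slab. Wang \cite{Wa} found the sharp threshold for the inhibition of RT instability by such a field. Jiang and Jiang \cite{JJ} treated compressible fluids, and showed that a discriminant $\Xi$ of the linear energy decides the nonlinear problem; see also \cite{JJ2}. Their paper is our starting point. In these stability theorems every field line is tied to the wall, so that the magnetic tension controls the displacement through a Poincar\'e inequality. Without line-tying, stability is known for uniform fields in the whole space \cite{LXZ,AZ}, and on $\mathbb T^3$ under symmetry or Diophantine conditions \cite{PZZ,CZZ,LLWX}. In two dimensions, Jiang, Jiang and Zhao \cite{JJZ} proved RT inhibition by a horizontal field, and Cai, Han and Zhao \cite{CHZ} recently treated parallel fields of variable strength that do not vanish. The equilibrium field lines are straight in all these works. For curved fields there are variational stability results \cite{Wo,AK,Mo2,Ab}, which give neither global regularity nor convergence, and instability results such as \cite{BGT}. Other approaches to magnetic relaxation \cite{Mo1} can be found in \cite{BFV,CP,CL}.

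This leaves the question for which the energy principle was devised: \emph{is a toroidal equilibrium that passes the test nonlinearly stable?} No field line in the interior reaches the wall. Moreover, shear forces the field lines to close up on a dense set of \emph{resonant surfaces}, and there the tension degenerates. These surfaces are the classical sites of singular currents \cite{Gr,HK}. Hence it is not clear that a perturbed plasma stays smooth, or that it relaxes without forming current sheets. In this article we show that it does both.

We now formulate the problem. Let $\mathcal O$ be a smooth solid torus in $\mathbb R^3$. (A periodic cylinder is also allowed in the two theorems below.) The velocity $v$, the magnetic field $M$ and the pressure $P$ of a homogeneous incompressible fluid with viscosity $\mu>0$ and zero resistivity satisfy
\begin{equation}\label{mhd}
\begin{cases}
v_t+v\cdot\nabla v-\mu\Delta v+\nabla P=\curl M\times M&\text{in }\mathcal O,\\
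M_t=\curl(v\times M),\quad \dv v=\dv M=0&\text{in }\mathcal O,\\
v=0,\quad M\cdot\vec n=0&\text{on }\partial\mathcal O.
\end{cases}
\end{equation}
An equilibrium is a solution $(v,M)=(0,\bar M)$, smooth up to the boundary. Thus
\[
\bar j\times\bar M=\nabla\bar P,\qquad \bar j:=\curl\bar M .
\]
Put $\mathbb T:=\mathbb R/2\pi\mathbb Z$ and
\begin{gather*}
\Omega:=\{x\in\mathbb R^2\times\mathbb T:\ r<1\},\qquad r:=(x_1^2+x_2^2)^{1/2},\qquad s:=r^2/2,\\
Z_1:=x_1\partial_2-x_2\partial_1,\qquad Z_2:=\partial_3 .
\end{gather*}
We choose the unit of length so that $\mathcal O$ and $\Omega$ have the same volume, and make three assumptions.
\begin{enumerate}
\item[(F)] \emph{Nested flux surfaces.} There is a smooth diffeomorphism $\overline\Omega\to\overline{\mathcal O}$ with Jacobian one such that, in these coordinates,
\[
\bar M=\omega_1(s)Z_1+\omega_2(s)Z_2,\qquad \bar j=j_1(s)Z_1+j_2(s)Z_2,
\]
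with $\omega_l,j_l\in C^\infty[0,1/2]$.
\item[(S)] \emph{Magnetic shear.} $\omega_1\omega_2'-\omega_2\omega_1'\neq0$ on $[0,1/2]$.
\item[(D)] \emph{Non-resonant axis.} There are $c,\nu>0$ such that $|k\cdot\omega(0)|\geq c|k|^{-\nu}$ for all $k\in\mathbb Z^2\setminus\{0\}$.
\end{enumerate}
The coordinates in (F) are those of Hamada \cite{Ha}. Near a regular pressure surface they come from Arnold's structure theorem \cite{AK}, and their smoothness at a non-degenerate elliptic axis is proved in \cite{BDM}. The ratio $\omega_1/\omega_2$ is the rotational transform. Condition (D) concerns only its value on the axis $r=0$, and holds for almost every such value. The fields $Z_1,Z_2$ need not generate isometries of $\mathcal O$, so equilibria without Euclidean symmetry are allowed; see \cite{La} for recent constructions of such equilibria.

In Section \ref{sec:2} we rewrite \eqref{mhd} in flux coordinates and define the discriminant $\Xi$. In Section \ref{sec:3} we state that the equilibrium is asymptotically stable if $\Xi<1$, see Theorem \ref{thm:1}, and is not if $\Xi>1$, see Theorem \ref{thm:2}. Examples are given in Proposition \ref{pro:ex}. Sections \ref{sec:4}--\ref{sec:6} contain the proofs. To our knowledge, Theorem \ref{thm:1} is the first result of global regularity and asymptotic stability for a toroidally confined non-resistive plasma.

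\section{Reformulation in flux coordinates}\label{sec:2}

From now on we use the coordinates of (F). The symbols $\nabla$, $\Delta$, $\dv$, $\curl$, $\times$ and $|\cdot|$ denote the Cartesian operations in $x$, and $\int:=\int_\Omega\dd x$. Since the Jacobian is one, the divergence, the cross product of two vectors (a covector) and the curl of a covector (a vector) keep their form. So does the bracket
\[
[w,w']:=w\cdot\nabla w'-w'\cdot\nabla w,
\]
which equals $\curl(w'\times w)$ for divergence-free fields. The Euclidean metric becomes a smooth positive definite matrix $G(x)$, with inverse $(G^{ij})$. We write $(w,w')_G:=\int Gw\cdot w'$ and
\[
\cH:=\{w\in H^1_0(\Omega):\dv w=0\}.
\]

The fields $Z_1,Z_2$ generate an action of $\mathbb T^2$ on $\Omega$. We let them act on functions, vectors and covectors as Lie derivatives, and we denote the average over the action by $\Pi$. Every field is a sum of modes $w_k$, $k\in\mathbb Z^2$, with $Z_lw_k=ik_lw_k$. These modes are orthogonal in each $H^i$, and $|w_k|$ depends only on $r$. We write $w^r$ for the radial component of $w$, and $w^s:=w\cdot\nabla s=rw^r$. The space $\cK:=\Pi\cH$ consists of the fields in $\cH$ of the form $c_1(s)Z_1+c_2(s)Z_2$.

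\subsection{Transformed problem}

Define
\begin{equation}\label{D}
Dw:=[\bar M,w]=\omega_1Z_1w+\omega_2Z_2w-w^s\bar M',\qquad \bar M':=\omega_1'Z_1+\omega_2'Z_2 .
\end{equation}
The operator $D$ commutes with the torus action and vanishes on $\cK$. Both $D$ and its formal adjoint $D^*$ are combinations of $1,Z_1,Z_2$ with smooth coefficients. For $B:=M-\bar M$, the problem \eqref{mhd} reads as follows:
\begin{align}
&Gv_t+\cA v+D^*(GB)-\bar j\times B+\nabla p=\cN,\label{mom}\\
&B_t=Dv+[B,v],\qquad v\in\cH.\label{ind}
\end{align}
Here $\cA=-\mu G^{ij}G\partial_i\partial_j+(\text{lower order})$ is the viscous operator. Its form $\Psi(w,w'):=\int\cA w\cdot w'$ is symmetric and coercive on $H^1_0$. The term $\cN$ is the Euclidean divergence of $B\otimes B-v\otimes v$. It equals $G(B\cdot\nabla B-v\cdot\nabla v)$ plus undifferentiated quadratic terms.

Let $\zeta(\cdot,t)$ be the flow of $v$, starting from a volume-preserving diffeomorphism $\zeta_0$ that is the identity on $\partial\Omega$. As in \cite{Wa,JJ}, we consider \emph{dynamically accessible} fields $M_0=\zeta_{0*}\bar M$, where $\zeta_*$ denotes the push-forward. Then $M=\zeta_*\bar M$ for all times. In place of the displacement $\zeta-x$, we shall use the unknowns
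\[
V_0:=tv,\qquad V_l:=\zeta_*Z_l-Z_l\quad(l=1,2),\qquad \sigma:=s\circ\zeta^{-1}-s .
\]
The fields $B$ and $V:=(V_0,V_1,V_2)$ belong to $\cH$, and $\sigma=0$ on $\partial\Omega$. Put
\[
Z_0:=t\partial_t,\qquad \tilde Z_0:=Z_0+1,\qquad \tilde Z_l:=Z_l\quad(l=1,2),
\]
so that $\partial_tZ_l=\tilde Z_l\partial_t$. The fields $\zeta_*Z_1$, $\zeta_*Z_2$ and $M$ commute and are transported by the flow. Hence, for $0\leq i,l\leq2$,
\begin{align}
&\partial_tV_l+[v,V_l]=\tilde Z_lv,\label{Vt}\\
&Z_lB=[M,V_l]=DV_l+[B,V_l],\label{ZB}\\
&Z_iV_l-Z_lV_i+[V_i,V_l]=0.\label{MC}
\end{align}
Pushing forward the identities $\bar M=\omega_1Z_1+\omega_2Z_2$ and $\nabla s=Z_1\times Z_2$, we also get
\begin{align}
&B=\sum_{l=1}^2\omega_l(s+\sigma)V_l+B^\sharp,\qquad B^\sharp:=\sum_{l=1}^2\big(\omega_l(s+\sigma)-\omega_l(s)\big)Z_l,\label{Balg}\\
&\nabla\sigma=V_1\times Z_2+Z_1\times V_2+V_1\times V_2.\label{sig}
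\end{align}

\subsection{Linear analysis}

Define the antisymmetric form $\cJ(w,w'):=\int(\bar j\times w)\cdot w'$. For a covector field $a$ and $w\in\cH$, integration by parts gives
\begin{equation}\label{Jcurl}
\cJ(\curl a,w)=\int a\cdot[\bar j,w]=-\int\cL_{\bar j}a\cdot w .
\end{equation}
By (F), the Lie derivative $\cL_{\bar j}a$ is a combination of $a$, $Z_1a$, $Z_2a$ with smooth coefficients. We have $Dw=\curl(w\times\bar M)$ and $[\bar j,\bar M]=0$, so \eqref{Jcurl} shows that $\cJ(Dw,w')$ is symmetric on $\cH$. If $w\in\cK$, then $\bar j\times w$ is the gradient of a function of $s$. Hence
\begin{equation}\label{JK}
\cJ(w,w')=0\qquad\text{for }w\in\cK,\ w'\in\cH .
\end{equation}

In the linearized problem, $v=\phi_t$ and $B=D\phi$, where
\begin{equation}\label{lin}
(\phi_{tt},w)_G+\Psi(\phi_t,w)+\cW(\phi,w)=0\qquad\text{for all }w\in\cH,
\end{equation}
and
\[
\cW(w,w'):=(Dw,Dw')_G-\cJ(Dw,w')
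\]
is the potential energy form of \cite{BFKK}. Its first term is the stabilizing energy of bent field lines. Its second term contains the interchange and kink drives. We define the discriminant
\begin{equation}\label{Xi}
\Xi:=\sup_{w\in\cH,\ Dw\neq0}\frac{\cJ(Dw,w)}{(Dw,Dw)_G}.
\end{equation}
The \emph{stability condition} $\Xi<1$ says that $\cW(w,w)\geq c\|Dw\|^2_{L^2}$ for some $c>0$. The \emph{instability condition} $\Xi>1$ says that $\cW(w,w)<0$ for some $w$.

\section{Main results}\label{sec:3}

We first introduce some notation.

(1) For $\alpha\in\mathbb N^3$ we write $Z^\alpha:=Z_0^{\alpha_0}Z_1^{\alpha_1}Z_2^{\alpha_2}$, and similarly $\tilde Z^\alpha$. For a space $X$ of functions on $\Omega$ and for $t\geq1$, put
\[
|f|_{m,X}:=\sum_{|\alpha|\leq m}\|Z^\alpha f\|_X,\qquad
\|f\|_{m,X}:=\sum_{i+|\alpha|\leq m}t^{-i/2}\|\nabla^iZ^\alpha f\|_X .
\]
We omit $X$ when $X=L^2$, and $\|f\|:=\|f\|_{L^2}$. We call $t^{-i/2}\nabla^iZ^\alpha$ a \emph{weighted derivative} of order $i+|\alpha|$.

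(2) We use a multiplier norm and a norm for forces:
\[
\|f\|_{\fM}:=\sup_{\|g\|_{H^1}=1}\|fg\|,\qquad \|f\|_{\cF}:=\|f\|_{H^{1/8}}+\|r^8f\|_{L^\infty}.
\]

(3) The decay exponents are
\[
(a_0,a_1,a_2):=\Big(\frac58,\frac38,\frac1{24}\Big),\qquad (b_0,b_1):=\Big(\frac78,\frac{13}{24}\Big).
\]

(4) The constants $C$, $c$ and those implicit in $\lesssim$ may depend on $\mathcal O$, $\mu$, $\bar M$ and the number of derivatives, but not on time. The letter $\ell$ denotes an integer that depends only on $\nu$ and may vary from line to line. Finally, $\langle t\rangle:=1+t$.

(5) A pair $(v_0,\zeta_0)$ as in Section \ref{sec:2} is called \emph{admissible} if it is smooth and satisfies the usual compatibility conditions of all orders. This means that the values $\partial_t^iv|_{t=0}$, $i\geq0$, computed from \eqref{mhd}, belong to $\cH$.

\subsection{Stability result}

\begin{thm}\label{thm:1}
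Assume \textup{(F)}, \textup{(S)}, \textup{(D)} and $\Xi<1$. There are an integer $k_0=k_0(\nu)$ and a constant $\varepsilon_0>0$ with the following property. If $(v_0,\zeta_0)$ is admissible and
\[
\varepsilon:=\|v_0\|_{H^{k_0}}+\|\zeta_0-x\|_{H^{k_0}}\leq\varepsilon_0,
\]
then \eqref{mhd} has a unique global smooth solution with the initial data $(v_0,\zeta_{0*}\bar M)$. For all $t\geq0$, it satisfies
\begin{align}
&\langle t\rangle^{11/8}\|v\|_{H^1}+\langle t\rangle^{7/8}\|M-\bar M\|+\langle t\rangle^{13/24}\|M-\bar M\|_{H^1}\lesssim\varepsilon,\label{main1}\\
&\langle t\rangle^{26/25}\|v\|_{C^1}+\langle t\rangle^{1/25}\|M-\bar M\|_{C^1}+\|\zeta-x\|_{C^1}\lesssim\varepsilon.\label{main2}
\end{align}
In particular, the current density converges uniformly to $\bar j$.
\end{thm}

\begin{rem}
Dynamical accessibility is necessary for this conclusion. Indeed, if $\|v\|_{C^1}$ is integrable in time and $M\to\bar M$, then the flow converges in $C^1$ and its limit carries $M_0$ to $\bar M$. Admissible data are also plentiful. Any small smooth body force, switched on and off within a bounded time interval, produces such data from the equilibrium. We have not tried to minimize $k_0$, and we do not claim that the rates are optimal.
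\end{rem}

We briefly describe the proof. On the mode $k$, the tension vanishes on the surface $k\cdot\omega(s)=0$. Near this surface the solution develops a layer of width $t^{-1/4}$, and near the wall a layer of width $t^{-1/2}$. Hence the decay is slow, and we must allow high radial derivatives to grow. (Wall layers limit the decay in a similar way in the Stokes-transport system \cite{DGL}.) We use the two-tier scheme of Guo and Tice \cite{GT}, as do \cite{Wa,JJ}, with three further ingredients.

First, shear yields inequalities of Hardy and Heisenberg type, which replace the Poincar\'e inequality; see Lemma \ref{lem:shear}. The Hardy inequality is the mechanism behind the criteria in \cite{Su,Ne}. Resolvent estimates turn these inequalities into linear decay up to the $H^2$ level, see Proposition \ref{pro:lin}. This is just enough to make $\|\nabla v\|_{L^\infty}$ integrable in time.

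Second, we estimate the transported symmetries $\zeta_*Z_l$ rather than the flow map. The use of transported vector fields goes back to Chemin's work on vortex patches \cite{Ch}. Here it has the effect that the main nonlinear terms are brackets. In a bracket, a radial derivative always comes with a radial component, which decays faster. This makes all nonlinear terms subcritical.

Third, the linear estimates lose derivatives. We recover them by an energy estimate whose growth exponent does not depend on the number of derivatives, see Proposition \ref{pro:high}. The current term is not small in this estimate. It is converted into a time derivative by pulling the energy principle back along the flow.

\subsection{Instability result}

The condition $\Xi<1$ is sharp, apart from the critical case $\Xi=1$, which we do not treat.

\begin{thm}\label{thm:2}
Assume \textup{(F)} and $\Xi>1$. Then \eqref{lin} has a smooth solution $e^{\Lambda t}w\neq0$ with $\Lambda>0$. Moreover, there are admissible data, arbitrarily small in any given Sobolev norm, for which no global smooth solution satisfies $\|M-\bar M\|\to0$.
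\end{thm}

\subsection{Verification of the stability condition}

\begin{pro}\label{pro:ex}
\textup{(1)} Let $\mathcal O\subset\mathbb R^3$ and assume \textup{(F)} and \textup{(S)}. Suppose that $\bar j=\kappa\bar M+j^*$, where $\kappa$ is constant and $j^*=0$ for $r\leq r_0$, with $r_0>0$. Then
\[
\Xi\leq C_{\mathcal O}|\kappa|+C\|j^*\|_{L^\infty},\qquad C_{\mathcal O}:=\sup_{y\in\mathcal O}\int_{\mathcal O}\frac{\dd y'}{4\pi|y-y'|^2},
\]
where $C$ depends only on $r_0$, $G$ and $\omega$.

\textup{(2)} In every circular torus of revolution with sufficiently large aspect ratio, there are equilibria with non-constant pressure that satisfy all the hypotheses of Theorem \ref{thm:1}.
\end{pro}

\begin{proof}
(1) Let $Q=Dw$. The contribution of $\kappa\bar M$ to $\cJ(Q,w)$ is $\kappa\int Q\cdot(w\times\bar M)$. After extension by zero, $w\times\bar M$ differs from the Biot--Savart potential of $Q$ by a gradient. By Schur's test, this contribution is at most $C_{\mathcal O}|\kappa|(Q,Q)_G$.

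Next write $j^*=\beta\times\nabla s$, where $\beta=\beta_1(s)\dd\theta+\beta_2(s)\dd x_3$ and $\theta$ is the polar angle. Since $Q^s=\bar M\cdot\nabla w^s$, integration by parts shows that the contribution of $j^*$ is
\[
\int\big(w^s\beta\cdot Q-Q^s\beta\cdot w\big)=\int\big(2w^s\beta\cdot Q+(w^s)^2\beta\cdot\bar M'\big).
\]
We conclude by the Hardy inequality \eqref{hardy} below, whose proof does not use (D).

(2) Use cylindrical coordinates $(\varrho,\varphi,z)$ and Euclidean operations on $\mathcal O=\{(\varrho-R)^2+z^2<1\}$. Put $\bar M=R\big(\nabla u\times\nabla\varphi+(1+\kappa u)\nabla\varphi\big)$, where $u(\varrho,z)$ solves the Grad--Shafranov equation
\[
-(\partial_\varrho^2-\varrho^{-1}\partial_\varrho+\partial_z^2)u=\kappa(1+\kappa u)+\epsilon(\varrho/R)^2h'(u),\qquad u|_{\partial\mathcal O}=0 .
\]
Then $\bar j=\kappa\bar M+\epsilon R^{-1}h'(u)\partial_\varphi$ and $\bar P=\epsilon h(u)$.

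Let $\kappa$ range over a compact interval of small positive numbers, and let $\rho$ be the minor radius. For $1/R=\epsilon=0$, the solution is given in terms of Bessel functions by $1+\kappa u=J_0(\kappa\rho)/J_0(\kappa)$. It has a single critical point, which is non-degenerate. The rotational transform divided by $R$ becomes, up to sign,
\[
\frac{J_1(\kappa\rho)}{\rho J_0(\kappa\rho)}=\frac\kappa2\Big(1+\frac{\kappa^2\rho^2}{8}+O(\kappa^4)\Big).
\]
Its derivatives with respect to $\rho^2$ and $\kappa$ do not vanish. Choose a smooth $h'\neq0$ supported in a small interval $(0,u_*)$. By the implicit function theorem, the solution and the above properties persist for small $1/R$ and $\epsilon$.

The poloidal part of $\bar M$ is Hamiltonian for the area form $\varrho\,\dd\varrho\,\dd z$. Action-angle variables and the isochore Morse lemma \cite{CV} give smooth coordinates $(x_1,x_2)$ with constant Jacobian in which $u=u(s)$. Put $x_3=\varphi+\chi(x_1,x_2)$, where $\omega_1Z_1\chi=(\Pi-1)(\bar M\cdot\nabla\varphi)$. After rescaling lengths, we obtain (F) and (S), and (D) holds for almost every $\kappa$. The constant $C_{\mathcal O}$ is bounded uniformly in $R$, and the construction depends smoothly on $(\kappa,\epsilon)$. So part (1) gives $\Xi<1$ if $\kappa$, and then $1/R$ and $\epsilon$, are small.
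\end{proof}

\section{Preliminaries}\label{sec:4}

This section collects some known estimates, derives the inequalities that express magnetic shear, and establishes the linear decay.

\subsection{Well-known estimates}

(1) \emph{Embeddings.} Since $Z_2=\partial_3$, the Sobolev embeddings on the disk give, for every $\epsilon>0$ and $t\geq1$,
\begin{equation}\label{emb}
\|f\|_{L^\infty}\lesssim t^\epsilon\|f\|_{2,H^1},\qquad \|f\|_{\fM}\lesssim t^\epsilon\|f\|_2,\qquad \|f\|_{\fM}\lesssim\|f\|_{H^1}.
\end{equation}
The one-dimensional embedding in $r$, applied to each mode, gives
\begin{equation}\label{rad}
\|rf\|_{L^\infty}^2\lesssim|f|_2\,|f|_{2,H^1}.
\end{equation}

(2) \emph{Interpolation.} Let $X=H^i$, and take suprema over an interval $[t,2t]$ with $t\geq1$. Then
\begin{equation}\label{interp}
\sup\|f\|_{1,X}\lesssim\big(\sup\|f\|_X\big)^{1-1/q}\big(\sup\|f\|_{q,X}\big)^{1/q}.
\end{equation}
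For $Z_0$ this is the Landau--Kolmogorov inequality in the variable $\log t$.

(3) \emph{Stokes estimate.} If $w\in\cH$ and $\cA w+\nabla p=f$, then
\begin{equation}\label{stokes}
|w|_{m,H^{i+2}}+|\nabla p|_{m,H^i}\lesssim|f|_{m,H^i}.
\end{equation}
For $m=0$ this is the classical estimate in $\mathcal O$. The general case follows by induction, because each $Z_l$ preserves $\cH$ and gradients.

(4) \emph{Local well-posedness.} For admissible data, \eqref{mhd} has a unique maximal smooth solution. It can be continued as long as $\|(v,M)\|_{H^{10}}$ stays bounded. For each $k$ there is $k_0$ such that, for every $t_0$ and all sufficiently small $\varepsilon$, the solution exists on $[0,t_0]$ and
\begin{equation}\label{local}
\|(v,B,\zeta-x)\|_{C^k(\overline\Omega\times[0,t_0])}\leq C(t_0)\varepsilon .
\end{equation}
The same holds in the presence of a smooth body force of size $\varepsilon$. These facts come from the standard iteration. The nonstationary Stokes system with compatible data (see \cite{Te}) maps forces in $L^2_tH^{2k}\cap H^k_tL^2$ to velocities in $L^2_tH^{2k+2}\cap H^{k+1}_tL^2$. The induction equation then returns the force $\dv(M\otimes M)$ in $L^\infty_tH^{2k}\cap W^{k,\infty}_tL^2$.

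\subsection{Estimates involving magnetic shear}

\begin{lem}\label{lem:shear}
Assume \textup{(F)}, \textup{(S)} and \textup{(D)}. There is $\gamma=\gamma(\nu)\in(0,1/8]$ such that every $w\in\cH$ with $\Pi w=0$ satisfies
\begin{align}
&\|rw^s\|\lesssim\|Dw\|,\label{hardy}\\
&\|w\|\lesssim|Dw|_\ell^{1/2}|\nabla w|_\ell^{1/2},\label{heis}\\
&\|w\|\lesssim\|Dw\|^{1/4+2\gamma}\|\nabla w\|^{3/4-2\gamma},\label{heis0}\\
&\Big|\int f\cdot w\Big|\lesssim|f|_{\ell,\cF}\|Dw\|^{3/4}\|\nabla w\|^{1/4},\label{dual}\\
&\|r^2w^r\|_{L^\infty}\lesssim|w|_{3,L^1}\lesssim|Dw|_\ell^{3/4}|\nabla w|_\ell^{1/4},\label{wr1}\\
&\|w^r\|_{L^\infty}\lesssim|Dw|_\ell^{3/4}|\nabla w|_\ell^{1/4}+|Dw|_{\ell,L^\infty}.\label{wr2}
\end{align}
\end{lem}

\begin{proof}
Let first $w$ be a smooth mode with $k\neq0$. Put $Q=Dw$, $E=\|Q\|$, $H=\|\nabla w\|$ and $g(s)=k\cdot\omega(s)/|k|$. By (S), $g^2+g'^2\geq c$ uniformly in $k$. By \eqref{D},
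\begin{equation}\label{mode}
i|k|gw=Q+w^s\bar M',\qquad i|k|gw^s=Q^s .
\end{equation}

(1) For $\varphi\in H^1_0(0,1/2)$, integration by parts in $s$ gives
\[
\int_0^{1/2}g'^2|\varphi|^2\dd s=\int_0^{1/2}\big(gg''|\varphi|^2+2g'\operatorname{Re}((g\varphi)'\overline\varphi)\big)\dd s .
\]
Hence $\|\varphi\|_{L^2}\lesssim\|g\varphi\|_{H^1}$. We take $\varphi=rw^s$. Since $|Q^s|\leq r|Q|$, and $\dv Q=0$ gives $r|\partial_sQ^s|\lesssim|k||Q|$, we obtain \eqref{hardy}.

(2) Let $r_k=c|k|^{-(\nu+1)/2}$ with $c$ small. By (D), $|k\cdot\omega|\gtrsim|k|^{-\nu}$ for $r\leq r_k$. Thus \eqref{mode} gives
\begin{equation}\label{core}
|w|\lesssim|k|^{2\nu}|Q|\qquad\text{for }r\leq r_k .
\end{equation}

(3) For $h>0$, the set $\{|g|\leq h\}$ has length $\lesssim h$, and $\int_{|g|\geq h}g^{-2}\dd s\lesssim h^{-1}$. So a function $\varphi$ on $[\rho^2/2,1/2]$ that vanishes at $1/2$ satisfies
\begin{align*}
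\|\varphi\|_{L^2}&\lesssim\big(h\|\varphi\|_{L^2}\|\varphi'\|_{L^2}\big)^{1/2}+h^{-1}\|g\varphi\|_{L^2},\\
\|\varphi\|_{L^1}&\lesssim h^{1/2}\|\varphi\|_{L^2}+h^{-1/2}\|g\varphi\|_{L^2}.
\end{align*}
Take $\varphi=|w|$. Then $\|\varphi'\|_{L^2}\lesssim H/\rho$, while $\|g\varphi\|_{L^2}\lesssim E/(\rho|k|)$ by \eqref{mode} and \eqref{hardy}. Optimizing in $h$, we find
\begin{equation}\label{outer}
\|w\|_{L^2(r\geq\rho)}\lesssim\rho^{-1}|k|^{-1/2}(EH)^{1/2},\qquad \|w\|_{L^1(r\geq\rho)}\lesssim\rho^{-1}E^{3/4}H^{1/4}.
\end{equation}
Moreover, $\dv w=0$ gives $|\partial_r(rw^r)|\lesssim|k||w|$, and so $r^2|w^r|\lesssim|k|\|w\|_{L^1}$. We now take $\rho=r_k$, use \eqref{core} and sum over $k$. Negative powers of $r_k$ cost only powers of $|k|$. This proves \eqref{heis} and \eqref{dual}--\eqref{wr2}.

(4) Put $e=E/H\lesssim1$. By step (3), $\|w\|\lesssim|k|^\ell e^{1/2}H$. On the other hand, the Sobolev embedding on the disk gives $\|w\|_{L^2(r\leq\rho)}\lesssim\rho^{4\theta}H$ for every $\theta<1/4$. With $\rho=c(e/|k|)^{1/4}$ in \eqref{outer}, this yields $\|w\|\lesssim(e/|k|)^\theta H$. We use the first bound if $|k|\leq e^{-1/(8\ell)}$, and the second one otherwise. Then
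\[
\|w\|\lesssim\big(e^{3/8}+e^{\theta(1+1/(8\ell))}\big)H .
\]
Both exponents exceed $1/4$ when $\theta$ is close to $1/4$. H\"older's inequality in $k$ gives \eqref{heis0}.
\end{proof}

Lemma \ref{lem:shear} says nothing about $\cK$, where only the viscosity acts. For a covector field $f$, define $\sK f\in\cK$ by $\Psi(\sK f,w)=\int f\cdot w$ for all $w\in\cK$. Then $\sP:=\sK\cA$ is the $\Psi$-orthogonal projection of $\cH$ onto $\cK$.

\begin{lem}\label{lem:K}
We have $\|\sK f\|_{H^2}\lesssim\|f\|$ and $|\cA\sK f|_{m,\cF}\lesssim\|f\|_{\cF}$ for time-independent $f$ and every $m$. Moreover, $\|\sP w\|_{H^i}\lesssim\|w\|_{H^i}$ for $w\in\cH$ and $i=0,1,2$.
\end{lem}

\begin{proof}
Average the form $\Psi$ over the torus action. The result is a coercive form with smooth, strongly elliptic coefficients. The solution of its Stokes problem with the force $\Pi f$ is invariant by uniqueness, and so it equals $\sK f$. The regularity theory of generalized Stokes systems \cite{GM} gives $\|\sK f\|_{H^{2+\theta}}\lesssim\|f\|_{H^\theta}$ for $\theta=0,1$, and hence for $\theta=1/8$.

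The two non-zero cylindrical components $y(r)$ of $\sK f$ solve a second order system of ordinary differential equations with a uniformly positive leading matrix. Thus $|y''|\lesssim r^{-1}|y'|+r^{-2}|y|+|\Pi f|$. Together with \eqref{rad}, this gives the weighted bound. The operators $Z_l$ fall only on the coefficients of $\cA$, because $\sK f$ is invariant.

The bounds for $\sP$ are now clear for $i=1,2$. For $i=0$ we use
\[
\int f\cdot\sP w=\Psi(\sK f,w)\lesssim\|f\|\|w\|.\qedhere
\]
\end{proof}

\subsection{Linear decay under the stability condition}

\begin{pro}\label{pro:lin}
Assume \textup{(F)}, \textup{(S)}, \textup{(D)} and $\Xi<1$. Let $\phi,f_1,f_2$ be smooth on $\overline\Omega\times[0,T]$ and vanish for $t\leq1$. Suppose that $\phi\in\cH$, that $f_2=0$ on $\partial\Omega$, and that
\begin{equation}\label{linf}
(\phi_{tt},w)_G+\Psi(\phi_t,w)+\cW(\phi,w)=\int(f_1\cdot w+f_2\cdot Dw)\quad\text{for all }w\in\cH .
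\end{equation}
If, for some $\epsilon>0$,
\begin{equation}\label{fhyp}
t|f_1|_{m+\ell,\cF}+t^{b_0}|f_2|_{m+\ell}+t^{b_1}|f_2|_{m+\ell,H^1}\leq At^{-\epsilon},
\end{equation}
then $\psi:=\phi-\Pi\phi$ satisfies
\begin{equation}\label{lindecay}
\sum_{i=0}^2t^{a_i}|\psi|_{m,H^i}+\sum_{i=0}^1t^{b_i}|D\psi|_{m,H^i}\lesssim A .
\end{equation}
\end{pro}

\begin{proof}
We divide the proof into three steps.

(1) \emph{The resolvent.} On the complexification of $\cH$, put
\begin{align*}
\mathfrak a_\lambda&:=\lambda^2(\cdot,\cdot)_G+\lambda\Psi+\cW,\\
\|w\|_{(\lambda)}^2&:=|\lambda|^2\|w\|^2+|\lambda|\|\nabla w\|^2+\cW(w,w).
\end{align*}
Let $q_0,q_1,q_2\geq0$ be the values of $(\cdot,\cdot)_G$, $\Psi$, $\cW$ at $(w,w)$. Then $q_0,q_2\leq Cq_1$. For $\lambda=|\lambda|e^{i\theta}$ and $q:=|\lambda|q_0+q_2/|\lambda|$, we have
\begin{align*}
\operatorname{Re}\big(\mathfrak a_\lambda(w,w)/\lambda\big)&=q_1+q\cos\theta,\\
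\big|\operatorname{Im}\big(\mathfrak a_\lambda(w,w)/\lambda\big)\big|&\geq(q-2Cq_1)|\sin\theta| .
\end{align*}
Hence $|\mathfrak a_\lambda(w,w)|\gtrsim\|w\|_{(\lambda)}^2$ in a sector $|\theta|\leq\theta_0$ with $\pi/2<\theta_0\leq3\pi/4$. By the Lax--Milgram theorem, $\mathfrak a_\lambda$ has an analytic inverse $R(\lambda)$ in this sector, which is uniformly bounded from the dual of $\|\cdot\|_{(\lambda)}$ to $\|\cdot\|_{(\lambda)}$.

This bound persists with any number of derivatives $Z_1,Z_2$ on both sides. Indeed, conjugate $\mathfrak a_\lambda$ by the torus action. The term $\cJ(D\cdot,\cdot)$ is invariant. The other terms depend smoothly on the group element, and their derivatives are bounded forms for $\|\cdot\|_{(\lambda)}$, because $\|Dw\|^2\lesssim\cW(w,w)$.

Let $f=f_1+D^*f_2$ be independent of time, and put $w=w_\lambda:=R(\lambda)f-\lambda^{-1}\sK f_1$. With $Q=Dw$, we have
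\begin{equation}\label{res}
\lambda^2Gw+\lambda\cA w+D^*(GQ-f_2)-\bar j\times Q+\nabla p=f_\lambda:=(f_1-\cA\sK f_1)-\lambda G\sK f_1 .
\end{equation}
Let $|\lambda|\leq1$, and define
\[
F_1:=|f_1|_{m+\ell,\cF},\quad F_2:=|f_2|_{m+\ell},\quad F_3:=|f_2|_{m+\ell,H^1},\quad K:=|\lambda|^{-1/8}F_1+F_2 .
\]
The force $f_1-\cA\sK f_1$ and its derivatives in $Z_1,Z_2$ annihilate $\cK$, so we may estimate them by \eqref{dual} and Lemma \ref{lem:K}. Since $\|Dw'\|^{3/4}\|\nabla w'\|^{1/4}\lesssim|\lambda|^{-1/8}\|w'\|_{(\lambda)}$, we obtain
\begin{equation}\label{R1}
|\lambda|^{1/2}|w|_{m+2,H^1}+|Q|_{m+2}\lesssim K .
\end{equation}
Then \eqref{stokes} gives $|\lambda||w|_{m+1,H^2}+|\nabla p|_{m+1}\lesssim K$.

(2) \emph{Second derivatives.} We claim that, for $|\lambda|\leq1$,
\begin{equation}\label{R2}
|\lambda|^{1/2}|w|_{m,H^2}+|Q|_{m,H^1}\lesssim|\lambda|^{-1/3}K+F_3 .
\end{equation}
Put $L:=|\lambda|^{1/2}\|w\|_{H^2}+\|Q\|_{H^1}$. We multiply \eqref{res} by $-\Delta\overline w=\curl\curl\overline w$, integrate, and consider the terms in order.

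The first term is $O(K^2)$. The viscous term equals
\[
\lambda I_1+O\big(|\lambda||w|_{1,H^1}\|w\|_{H^2}\big)=\lambda I_1+O(KL),\qquad I_1:=\mu\int G^{ij}G\partial_i\partial_kw\cdot\partial_j\partial_k\overline w .
\]
Indeed, the difference of the principal parts consists of null forms $\partial_jy\,\partial_ky'-\partial_ky\,\partial_jy'$ in first derivatives $y,y'$ of $w,\overline w$. Near the wall, each product in a null form contains a tangential derivative. Away from the wall we integrate by parts.

The commutator of $D$ and $\Delta$ is $O(|w|_{1,H^1})$ in $L^2$, by \eqref{D}. Since $Q$ and $f_2$ vanish on the wall, the third term equals
\[
I_2+O\big((K+F_3)L+|\lambda|^{-1/2}K^2\big),\qquad I_2:=\int G\partial_kQ\cdot\partial_k\overline Q .
\]
By \eqref{Jcurl}, the current term is $O(|Q|_1\|\nabla w\|)=O(|\lambda|^{-1/2}K^2)$.

The pressure term is the boundary integral of $\pm(\vec n\times\nabla p)\cdot\curl\overline w$. By the trace inequality, it is bounded by
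\[
C|\nabla p|_1\|w\|_{H^1}^{1/2}\|w\|_{H^2}^{1/2}\lesssim|\lambda|^{-1/2}K^{3/2}L^{1/2}.
\]
Finally, the right-hand side is bounded by
\[
C\|f_\lambda\|_{H^{1/8}}\|w\|_{H^{15/8}}\lesssim|\lambda|^{-3/8}K^{9/8}L^{7/8}.
\]
In our sector, $L^2\lesssim|\lambda I_1+I_2|+K^2$. Young's inequality now gives $L\lesssim|\lambda|^{-1/3}K+F_3$. When $Z^\alpha$ is applied to \eqref{res}, the commutators contribute at most $CL$ times $K$ plus the analogues of $L$ of lower order. So \eqref{R2} follows by induction.

For $|\lambda|\geq1$, the bound for $R(\lambda)$ and \eqref{stokes} give $|w|_{m+1,H^2}\lesssim|\lambda|^{-1}(F_1+F_2)$. In particular, \eqref{R1} with $m$ derivatives and \eqref{R2} hold in the whole sector.

(3) \emph{Duhamel's formula.} Define
\[
S(\tau)f:=\frac1{2\pi i}\int_\Gamma e^{\lambda\tau}(1-\Pi)w_\lambda\,\dd\lambda,
\]
where $\Gamma$ consists of the arc $|\lambda|=1/\tau$ in the sector and the two boundary rays. Note that $(1-\Pi)w_\lambda=(1-\Pi)R(\lambda)f$. The above estimates show that each $S_j:=(\tau\partial_\tau)^jS(\tau)$ satisfies
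\begin{align*}
\langle\tau\rangle^{-1/2}|S_jf|_{m,H^1}+|DS_jf|_m&\lesssim\langle\tau\rangle^{-7/8}F_1+\langle\tau\rangle^{-1}F_2,\\
\langle\tau\rangle^{-1/2}|S_jf|_{m,H^2}+|DS_jf|_{m,H^1}&\lesssim\langle\tau\rangle^{-13/24}F_1+\langle\tau\rangle^{-2/3}F_2+\langle\tau\rangle^{-1}F_3,
\end{align*}
where the norms involve only $Z_1,Z_2$.

Extend $\phi$ smoothly to a function of compact support in time. The Laplace transform gives $\psi=S*(f_1+D^*f_2)$ on $[0,T]$. Moreover, $Z_0(S*f)=S_1*f+S*\tilde Z_0f$. We convolve the two kernel estimates with \eqref{fhyp}. The results are $O(At^{-7/8})$ and $O(At^{-13/24})$, respectively. This gives four of the bounds in \eqref{lindecay}. The bound with $a_0=(b_0+a_1)/2$ follows from \eqref{heis}, after increasing $\ell$.
\end{proof}

\section{Proof of Theorem \ref{thm:1}}\label{sec:5}

The key step is an \emph{a priori} estimate. Let $N$ be a large multiple of $6$, and $n:=2N/3$. Define
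\begin{align*}
\cE_L&:=\sum_{i=0}^2t^{a_i}\|V\|_{n,H^i}+\sum_{i=0}^1t^{b_i}\|(B,DV)\|_{n,H^i},\\
\cE_H&:=\|B\|_N+t^{-1/2}\|V\|_{N-1,H^1},\qquad \cD_H:=\|v\|_{N,H^1}+t^{-1/2}\cE_H .
\end{align*}
Choose $k_0$ so that \eqref{local} holds with $k=N+3$. Consider a smooth solution on $[0,T]$, $T\geq2$, for which
\begin{equation}\label{boot}
\delta:=\varepsilon+\sup_{1\leq t\leq T}\big(\cE_L+t^{-2}\cE_H\big)
\end{equation}
is sufficiently small. Throughout this section, $1\leq t\leq T$.

We use two conventions. The letter $m$ stands for any number of the form $n+\ell$. The symbol $t^{a+}$ stands for $t^{a+\epsilon}$, where $\epsilon>0$ can be prescribed arbitrarily, provided that $N$ is large in terms of $\epsilon$ and $\ell$. Only finitely many such choices are made, so in the end $N$ depends only on $\nu$.

\subsection{Estimates of nonlinear terms}

By \eqref{interp} and \eqref{boot}, each weighted derivative beyond the order $n$ costs a factor $t^{C/N}$, with an absolute constant $C$. Hence
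\begin{equation}\label{low}
\|V\|_{m,H^i}\lesssim\delta t^{-a_i+},\qquad \|(B,DV)\|_{m,H^i}\lesssim\delta t^{-b_i+}.
\end{equation}
By \eqref{emb}, an $L^2$ bound gives the same bound in $\fM$, and an $H^1$ bound gives the same bound in $L^\infty$. In particular,
\begin{equation}\label{mult}
\begin{aligned}
&\|B\|_{m,\fM}\lesssim\delta t^{-7/8+},\qquad \|\nabla V\|_{m,L^\infty}+\|\nabla^2V\|_{m,\fM}\lesssim\delta t^{-1/24+},\\
&\|V\|_{m,\fM}+\|B\|_{m,L^\infty}+\|\nabla B\|_{m,\fM}\lesssim\delta t^{-13/24+}.
\end{aligned}
\end{equation}
Since $v=V_0/t$, the norm $\|v\|_{C^1}$ is integrable in time. Thus
\begin{equation}\label{flow}
\|\zeta-x\|_{C^1}\lesssim\delta .
\end{equation}

\begin{lem}\label{lem:null}
Let $W$ be a weighted derivative of some $V_l$, of order at most $m$. Then, for every scalar function $f$,
\begin{equation}\label{null}
|W\cdot\nabla f|\lesssim\delta t^{-1/24+}\big(|Z_1f|+|Z_2f|+t^{-1/2}|\nabla f|\big).
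\end{equation}
Moreover,
\begin{align}
\|V\cdot\nabla V\|_{m,H^i}&\lesssim\delta^2t^{-a_i-1/24+}\qquad(i=0,1,2),\label{VV}\\
\|V\cdot\nabla B\|_{m,H^i}+\|B\cdot\nabla V\|_{m,H^i}&\lesssim\delta^2t^{-b_i-1/24+}\qquad(i=0,1),\label{VB}\\
|\nabla^2(V\cdot\nabla V)|_{m,\cF}+t|\cN|_{m,\cF}+t|V\times B|_{m,\cF}&\lesssim\delta^2t^{-1/48+}.\label{FF}
\end{align}
Here each $V$ stands for any $V_l$. The estimates \eqref{VV} and \eqref{VB} remain true if one factor is moved by the torus action.
\end{lem}

\begin{proof}
(1) If $W$ contains a factor $t^{-1/2}\nabla$, then $|W|\lesssim\delta t^{-13/24+}$, and \eqref{null} is clear. Otherwise $W\in\cH$. Since $\Pi W$ has no radial component, \eqref{wr2} gives $|W^r|\lesssim\delta t^{-13/24+}$. By continuity, the same bound holds for the first two components of $W$ on the axis. Hence, by \eqref{mult}, the azimuthal component is $O(\delta t^{-1/24+}(r+t^{-1/2}))$. The third component is $O(\delta t^{-3/8+})$. This proves \eqref{null}.

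(2) We expand the derivatives in \eqref{VV} and \eqref{VB} by Leibniz's rule. Terms of the form $W\cdot\nabla f$ are estimated by \eqref{null} and \eqref{low}. Every other term contains a factor $\nabla W$ or $\nabla^2W$, which we put in $L^\infty$ or $\fM$, respectively.

(3) By \eqref{low}, \eqref{mult} and \eqref{VV}, the left-hand side of \eqref{FF} is $O(\delta^2t^{-1/12+})$ if $|\cdot|_{m,\cF}$ is replaced by $\|\cdot\|_{m+1}$. Passing from $L^2$ to $H^{1/8}$ costs $t^{1/16}$, which gives $t^{-1/48+}$.

It remains to estimate the weighted supremum. By \eqref{rad}, \eqref{wr1} and \eqref{low}, the following quantities and their $Z$-derivatives up to the order $m$ are $O(\delta r^{-2}t^{e/24+})$:
\[
\begin{array}{c|cccccccc}
&V^r&V&\nabla V&\nabla^2V&\nabla^3V&B^r&B&\nabla B\\ \hline
e&-18&-12&-5&5&17&-21&-17&-7
\end{array}
\]
Write $V\cdot\nabla$ and $B\cdot\nabla$ in cylindrical coordinates. Since $\dv V=0$, we can express $\nabla V^r$ through $V$, $Z_1V$ and $Z_2V$. Up to $Z$-derivatives, smaller terms and coefficients of size $r^{-3}$, the quantity $\nabla^2(V\cdot\nabla V)$ therefore consists of
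\[
V^r\nabla^3V,\qquad V\nabla^2V,\qquad\nabla V\nabla V .
\]
Their exponents are $e=-1,-7,-10$. Similarly, $\cN$ consists of $B^r\nabla B$, $BB$ and $t^{-2}V\nabla V$, with $e\leq-28$. For $V\times B$ we have $e=-29$. This proves \eqref{FF}.
\end{proof}

\subsection{Estimates of averages}

The averages $\Pi B$, $\Pi V_1$ and $\Pi V_2$ are not damped by the linearized equations. They are controlled by dynamical accessibility.

\begin{lem}\label{lem:mean}
For $l=1,2$, we have
\begin{align*}
|\Pi V_l|_{m,H^i}&\lesssim\delta^2t^{-a_i-1/24+}\qquad(i=0,1,2),\\
|\Pi B|_{m,H^i}&\lesssim\delta^2t^{-b_i-1/24+}\qquad(i=0,1).
\end{align*}
\end{lem}

\begin{proof}
By \eqref{MC} and \eqref{ZB}, $Z_0\Pi V_l=-\Pi[V_0,V_l]$ and $Z_0\Pi B=\Pi[B,V_0]$. In view of Lemma \ref{lem:null}, it suffices to estimate the undifferentiated averages at a fixed time.

Let $g$ denote an element of the torus action, and $g'$ its constant Jacobian matrix. The formula $f\mapsto(g')^{-1}f\circ\zeta\circ g\circ\zeta^{-1}$ defines a second action of $\mathbb T^2$ on vector fields. Its generators are $Z_l+V_l\cdot\nabla$. Let $\hat\Pi$ be the average over this action.

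The second action preserves $L^1$ norms. It is also uniformly bounded on $H^i$, $i\leq2$, by \eqref{mult} and the energy estimate for transport equations. We compare the two actions by Duhamel's formula, and get
\begin{equation}\label{twoav}
\|(\Pi-\hat\Pi)f\|_X\lesssim\sup_g\|V\cdot\nabla(g^*f)\|_X\qquad\text{for }X=L^1,\ L^2,\ H^1,\ H^2 .
\end{equation}

By \eqref{flow}, $\eta:=x-\zeta^{-1}(x)$ is a well-defined vector field. We have $(\zeta_*Z_l)\cdot\nabla\zeta^{-1}=Z_l\circ\zeta^{-1}$, and $Z_l$ is affine. Hence $V_l=(Z_l+V_l\cdot\nabla)\eta$, and so $\hat\Pi V_l=0$. Now \eqref{twoav} and \eqref{VV} give the estimate of $\Pi V_l$. They also give
\[
\|\Pi V_l\|_{L^1}\lesssim\|V\|\|\nabla V\|\lesssim\delta^2t^{-1}.
\]

The average $\hat\Pi$ commutes with multiplication by functions of $s+\sigma$. So \eqref{Balg} gives $\hat\Pi B=\hat\Pi B^\sharp$, that is,
\[
\Pi B=(\Pi-\hat\Pi)B-(\Pi-\hat\Pi)B^\sharp+\Pi(B^\sharp-\sigma\bar M')+(\Pi\sigma)\bar M' .
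\]
The first term is estimated by \eqref{twoav} and \eqref{VB}. By \eqref{sig}, $\|(\sigma,B^\sharp)\|_{H^{i+1}}\lesssim\|V\|_{H^i}$ for $i=0,1$. Also, $\|V\|_{L^\infty}+\|\nabla V\|_{\fM}\lesssim\delta t^{-3/8+}$, and $B^\sharp-\sigma\bar M'$ is quadratic in $\sigma$. Hence the second and third terms are $O(\delta^2t^{-1+})$ in $L^2$ and $O(\delta^2t^{-3/4+})$ in $H^1$.

Finally, we average \eqref{sig} and use $W^{1,1}_0\subset L^2$ on the disk. This yields
\[
\|\Pi\sigma\|\lesssim\|\nabla\Pi\sigma\|_{L^1}\lesssim\delta^2t^{-1},\qquad \|\nabla\Pi\sigma\|\lesssim\delta^2t^{-2/3+}.
\]
All these rates are better than the required ones, $11/12$ and $7/12$.
\end{proof}

\subsection{Lower-order decay estimates}

Let $t_0\geq2$ be a number to be fixed later, and let $\varepsilon$ be so small that \eqref{local} holds. Put
\begin{equation}\label{A}
A:=C(t_0)\varepsilon+\delta^2+\delta t_0^{-1/2}.
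\end{equation}
No other constant below depends on $t_0$.

\begin{pro}\label{pro:low}
We have $\cE_L\lesssim A$ on $[1,T]$.
\end{pro}

\begin{proof}
(1) \emph{A potential.} For $l=1,2$, let $T_l$ be the operator $(Z_1^2+Z_2^2)^{-1}Z_l$ on the modes $k\neq0$, and zero on the mode $k=0$. It is a convolution over $\mathbb T^2$ with an integrable kernel, so it is bounded in all our norms. Define $\psi:=T_1V_1+T_2V_2\in\cH$. By \eqref{MC} and \eqref{ZB},
\begin{equation}\label{pot}
V_i-\Pi V_i=Z_i\psi+\sum_lT_l[V_i,V_l],\qquad B-\Pi B=D\psi+\sum_lT_l[B,V_l].
\end{equation}
Put
\[
\phi:=\psi+\int_1^t\Pi v\,\dd t',\qquad e:=t^{-1}\sum_lT_l[V_0,V_l]\in\cH,\qquad a:=\sum_lT_l(V_l\times B).
\]
Then $v=\phi_t+e$ and $B=D\phi+\Pi B+\curl a$. We insert these expressions in \eqref{mom}, and use \eqref{Jcurl} and \eqref{JK}. It follows that $\phi$ solves \eqref{linf} with
\[
f_1=\cN-Ge_t-\cA e-\cL_{\bar j}a,\qquad f_2=-G(\Pi B+\curl a).
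\]
By Lemmas \ref{lem:null} and \ref{lem:mean}, these forces satisfy \eqref{fhyp} with $C\delta^2$ in place of $A$ and $\epsilon=1/50$.

Multiply $\phi$ by a smooth function of $t$ that vanishes for $t\leq1$ and equals one for $t\geq2$. By \eqref{local}, this adds to $f_1$ a term of size $O(\varepsilon)$ supported in $[1,2]$. Proposition \ref{pro:lin} now shows that $\psi$ satisfies \eqref{lindecay}. By \eqref{pot} and the two lemmas,
\begin{equation}\label{tang}
|(V_1,V_2,V_0-\Pi V_0)|_{m,H^i}\lesssim At^{-a_i},\qquad |B|_{m,H^i}\lesssim At^{-b_i}.
\end{equation}

(2) \emph{The mean velocity.} We test \eqref{mom} with elements of $\cK$. The linear magnetic terms drop out, and we get $\sP v=\sK(\cN-Gv_t)$. Let $H^{-1}$ denote the dual of $H^1$. By Lemma \ref{lem:K} and duality, for $i=0,1,2$ and every $j$,
\begin{equation}\label{Pv}
\begin{aligned}
\|Z_0^j\Pi V_0\|_{H^i}\lesssim{}&\|Z_0^j(V_0-\Pi V_0)\|_{H^i}+t|v_t|_j\\
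&+t|B\otimes B-v\otimes v|_{j,H^{i-1}} .
\end{aligned}
\end{equation}
Here we have used $\Pi V_0=t\sP v-\sP(V_0-\Pi V_0)$. Let $j\leq m$. By \eqref{low} and \eqref{mult}, the last term is $O(\delta^2)$ times $t^{-3/4+}$, $t^{-5/12+}$ and $t^{-1/12+}$ for $i=0,1,2$, respectively. Moreover, $t|v_t|_m\lesssim\delta t^{-13/8+}$. We use this bound for $t\geq t_0$, and \eqref{local} for $t\leq t_0$. Thus $t|v_t|_m\lesssim At^{-5/8}$, and \eqref{tang} holds for $V_0$ itself.

(3) \emph{Normal derivatives.} We claim that
\begin{equation}\label{normal}
|B|_{m-i,H^i}\lesssim At^{i/2-25/24}\quad(i\geq1),\qquad |V|_{m-i,H^i}\lesssim At^{i/2-25/24}\quad(i\geq2),
\end{equation}
for $i\leq m$. Since $H^2$ is an algebra, \eqref{Balg} and \eqref{sig} give $|B|_{m,H^2}\lesssim|V|_{m,H^2}$. So the cases $i\leq2$ are already proved.

Let $i\geq3$, and assume the claim for $B$ with the index $i-2$. By \eqref{stokes} and \eqref{mom},
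\[
|v|_{m-i+1,H^i}\lesssim|B|_{m-i+2,H^{i-2}}+|(v_t,\cN)|_{m-i+1,H^{i-2}}\lesssim At^{i/2-49/24}.
\]
Here $\|\cN\|_m\lesssim\delta^2t^{-13/12+}$, and $v_t$ is treated as in step (2). This proves the claim for $V_0$.

Now let $F\in\{B,V_1,V_2\}$. Lemma \ref{lem:null} gives $|[v,F]|_{m-i,H^i}\lesssim\delta^2t^{i/2-50/24+}$. By \eqref{ind} and \eqref{Vt}, we get $\|\partial_tZ^\alpha F\|_{H^i}\lesssim At^{i/2-49/24}$ for $|\alpha|\leq m-i$. Since $i/2>25/24$, integration in time proves \eqref{normal}.

The estimates \eqref{tang} and \eqref{normal} control all terms of $\cE_L$ that contain $V$ or $B$. The terms with $DV$ then follow from \eqref{ZB} and \eqref{VB}.
\end{proof}

\subsection{Highest-order energy inequality}

In a product of weighted derivatives of total order at most $N$, one factor has order at most $N/2$. We call it the \emph{low} factor, and the other one the \emph{high} factor. The estimates \eqref{mult} and \eqref{null} apply to the low factor.

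\begin{lem}\label{lem:high}
Let $\partial$ be a weighted derivative, in which $Z$ may be replaced by $\tilde Z$.
\begin{enumerate}
\item[\textup{(1)}] If $\partial$ has order at most $N$, each term in the Leibniz expansion of $\partial[v,B]$ is $O(\delta t^{-1/2}\cD_H)$ in $L^2$, except the transport term, in which $v\cdot\nabla$ acts on the highest derivative of $B$.
\item[\textup{(2)}] If $\partial$ has order at most $N-1$, each term in the expansion of $\nabla\partial[v,V]$, except the transport term, is $O(\delta\cD_H)$ in $L^2$.
\item[\textup{(3)}] If $\partial$ has order at most $N-1$, each term in the expansion of $\partial[B,V]$ is $O(\delta\cE_H)$ in $L^2$.
\item[\textup{(4)}] $\|B\otimes B\|_N+\|v\otimes v\|_N\lesssim\delta\cD_H$.
\item[\textup{(5)}] Let $|\beta|\leq N-1$ and $\beta_1+\beta_2\geq1$, or let $|\beta|\leq N-2$ and $l=0$. Then $\|Z^\beta V_l\|\lesssim t^{3/8-\gamma}\cE_H$.
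\end{enumerate}
\end{lem}

\begin{proof}
We mark low and high factors by subscripts. In (1), the terms $v_{\rm lo}\cdot\nabla B_{\rm hi}$ and $B_{\rm hi}\cdot\nabla v_{\rm lo}$ are $O(\delta t^{-1}\cE_H)$, by \eqref{null} and \eqref{mult}. The terms $B_{\rm lo}\cdot\nabla v_{\rm hi}$ and $v_{\rm hi}\cdot\nabla B_{\rm lo}$ are $O(\delta t^{-1/2}\|v\|_{N,H^1})$. The same argument with $V$ in place of $v$ gives (3).

In (2), each term has the form $W\cdot\nabla\nabla h$, $\nabla W\nabla h$ or $h\nabla^2W$, where $W$ is low and $h$ is high. If $h$ comes from $v$, the term is $O(\delta\|v\|_{N,H^1})$. If $h$ comes from $V$, it is $O(\delta t^{-1}\|V\|_{N-1,H^1})$, since in the first form $h$ then has order at most $N-2$. Part (4) is immediate from \eqref{mult}.

We turn to (5). By \eqref{ZB} and (3), $\|DZ^\beta V_l\|\lesssim\cE_H$. Also, $\|\nabla Z^\beta V_l\|\leq t^{1/2}\cE_H$. So \eqref{heis0} gives the bound for $(1-\Pi)Z^\beta V_l$. The average vanishes unless $Z^\beta V_l=Z_0^jV_0$ with $j\leq N-2$. In that case we use \eqref{Pv} with $i=0$, together with
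\[
t|v_t|_j+t|v\otimes v|_j\lesssim t^{-1}|V_0|_{N-1},\qquad
t|B\otimes B|_{j,H^{-1}}\lesssim t\|B\|_{n,\fM}\cE_H\lesssim t^{1/8+}\cE_H.\qedhere
\]
\end{proof}

For $|\alpha|\leq N$, put $B_\alpha:=Z^\alpha B$ and $v_\alpha:=\tilde Z^\alpha v$. The next lemma is the nonlinear form of the energy principle.

\begin{lem}\label{lem:current}
For $0<|\alpha|\leq N$ there is a function $J_\alpha(t)$, with $|J_\alpha(1)|\lesssim\varepsilon^2$, such that
\begin{align}
&\cJ(B_\alpha,v_\alpha)=\frac12\frac{\dd}{\dd t}J_\alpha+O(\delta\cD_H^2),\label{J1}\\
&J_\alpha\leq\max\{\Xi,0\}(B_\alpha,B_\alpha)_G+C\delta\cE_H^2.\label{J2}
\end{align}
\end{lem}

\begin{proof}
Let $l$ be the smallest index with $\alpha_l\geq1$, and write $Z^\alpha=Z^{\alpha'}Z_l$. Put $w:=Z^{\alpha'}V_l$ and $\dot w:=w_t+[v,w]$. We apply $Z^{\alpha'}$ to \eqref{ZB} and $\tilde Z^{\alpha'}$ to \eqref{Vt}. This gives
\[
B_\alpha=[M,w]+\curl a,\qquad v_\alpha=\dot w+\curl b,
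\]
where
\[
a:=\sum_{\beta<\alpha'}\binom{\alpha'}{\beta}Z^\beta V_l\times Z^{\alpha'-\beta}B,\qquad
b:=\sum_{\beta<\alpha'}\binom{\alpha'}{\beta}Z^\beta V_l\times\tilde Z^{\alpha'-\beta}v .
\]
By Lemma \ref{lem:high}, $\|\curl a\|\lesssim\delta\cE_H$ and $\|\dot w\|_{H^1}\lesssim\cD_H$. Let $\hat\cJ$ be the form $\cJ$ with $\bar j$ replaced by $\zeta_*\bar j$. Then
\begin{equation}\label{split}
\begin{aligned}
\cJ(B_\alpha,v_\alpha)={}&\hat\cJ([M,w],\dot w)+(\cJ-\hat\cJ)([M,w],\dot w)\\
&+\cJ([M,w],\curl b)+\cJ(\curl a,v_\alpha).
\end{aligned}
\end{equation}

Let $u:=\zeta^*w\in\cH$ be the pull-back of $w$. Then $u_t=\zeta^*\dot w$ and $Du=\zeta^*[M,w]$. The map $\zeta$ preserves volume, and $\cJ(D\cdot,\cdot)$ is symmetric. So the first term in \eqref{split} is exactly
\[
\cJ(Du,u_t)=\frac12\frac{\dd}{\dd t}J_\alpha,\qquad J_\alpha:=\cJ(Du,u).
\]
By \eqref{flow}, $(Du,Du)_G=(B_\alpha,B_\alpha)_G+O(\delta\cE_H^2)$. Thus \eqref{J2} follows from \eqref{Xi}.

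We estimate the other three terms in order. The analogue of \eqref{Balg} for $\bar j$ gives $|\zeta_*\bar j-\bar j|\lesssim|V|+|\sigma|$. By \eqref{emb} and \eqref{sig}, $\|\sigma\|_{\fM}\lesssim\|V\|$. Hence the second term is $O(\delta t^{-1/2}\cE_H\cD_H)$.

By \eqref{Jcurl}, the third term is $O(\cE_H|b|_1)$, where only $Z_1,Z_2$ act on $b$. We put the low factor in $\fM$ and find $|b|_1\lesssim\delta t^{-1/2}\cD_H$.

By \eqref{Jcurl} again, the last term is bounded by a sum of integrals
\[
\int|Z^\beta V_l||Z^{\beta'}B||v_\alpha|,\qquad |\beta|+|\beta'|\leq N,\quad|\beta|\leq N-1 .
\]
If $Z^\beta V_l$ is low, we put it in $\fM$. Otherwise $Z^{\beta'}B$ is low. Our choice of $l$ then ensures that Lemma \ref{lem:high}(5) applies, and the integral is at most
\[
\|Z^\beta V_l\|\|Z^{\beta'}B\|_{\fM}\|v_\alpha\|_{H^1}\lesssim\delta t^{-1/2-\gamma+}\cE_H\cD_H .
\]
In all cases the error is $O(\delta t^{-1/2}\cE_H\cD_H)=O(\delta\cD_H^2)$. This proves \eqref{J1}.
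\end{proof}

\begin{pro}\label{pro:high}
We have $\cE_H\lesssim At^{3/2}$ on $[1,T]$.
\end{pro}

\begin{proof}
By Proposition \ref{pro:low}, $\|B\|+\|v\|_{H^1}\lesssim A$. This takes care of the terms with $\alpha=0$ below.

(1) \emph{Tangential derivatives.} Let $0<|\alpha|\leq N$. By \eqref{ind} and Lemma \ref{lem:high}(1),
\begin{equation}\label{Dv}
Dv_\alpha=(\partial_t+v\cdot\nabla)B_\alpha+O(\delta t^{-1/2}\cD_H)\qquad\text{in }L^2 .
\end{equation}
We apply $Z^\alpha$ to \eqref{mom} and test with $v_\alpha\in\cH$. The inertial term gives
\[
\frac12\frac{\dd}{\dd t}(v_\alpha,v_\alpha)_G+O(t^{-1}|v|_N^2).
\]
The viscous term gives $\Psi(v_\alpha,v_\alpha)+O(\|\nabla v_\alpha\|\sum_{\beta<\alpha}\|\nabla v_\beta\|)$. The current term is given by \eqref{J1}. The term with $\cN$ is $O(\delta\cD_H^2)$, by Lemma \ref{lem:high}(4).

For the remaining term, write $Z^\alpha(GB)=GB_\alpha+R_\alpha$. Here $R_\alpha$ is a combination of the $B_\beta$ with $\beta<\alpha$ and $\beta_0=\alpha_0$. By \eqref{Dv} and \eqref{null},
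\[
\int Z^\alpha(GB)\cdot Dv_\alpha=\frac{\dd}{\dd t}\Big(\frac12(B_\alpha,B_\alpha)_G+\int R_\alpha\cdot B_\alpha\Big)-\frac1t\int Z_0R_\alpha\cdot B_\alpha+O(\delta\cD_H^2).
\]

We sum with the weights $\varpi_\alpha:=\vartheta^{\alpha_0+2\alpha_1+2\alpha_2}$, where $\vartheta>0$ is small. Every linear commutator above, including $Z_0R_\alpha$, pairs the index $\alpha$ with an index $\beta$ such that $|\beta|\leq N$ and $\varpi_\alpha\leq\vartheta\varpi_\beta$. Hence it gains a factor $\vartheta^{1/2}$. With sums over $0<|\alpha|\leq N$, define
\begin{align*}
Y_0^2&:=\sum\varpi_\alpha(\|B_\alpha\|^2+\|v_\alpha\|^2),\qquad X_0^2:=\sum\varpi_\alpha\|\nabla v_\alpha\|^2,\\
\tilde\cE_0&:=\sum\varpi_\alpha\Big((v_\alpha,v_\alpha)_G+(B_\alpha,B_\alpha)_G-J_\alpha+2\int R_\alpha\cdot B_\alpha\Big).
\end{align*}
We fix $\vartheta$ small, use \eqref{J2} with $\Xi<1$, and apply Young's and Poincar\'e's inequalities to $t^{-1}|v|_N^2$. For some $c_0>0$, we obtain
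\begin{align}
&\tilde\cE_0\geq c_0Y_0^2-C(\delta\cE_H^2+A^2),\label{E01}\\
&\frac{\dd}{\dd t}\tilde\cE_0+c_0X_0^2\leq(c_0t^{-1}+Ct^{-2})Y_0^2+C(\delta\cD_H^2+A^2).\label{E02}
\end{align}

(2) \emph{Normal derivatives.} For $1\leq j\leq N$, put
\[
Y_j^2:=t^{-j}\sum_{|\alpha|\leq N-j}\|\nabla Z^\alpha(B,V)\|_{H^{j-1}}^2,\qquad X_j:=t^{-j/2}|v|_{N-j,H^{j+1}} .
\]
By \eqref{stokes}, \eqref{mom} and Lemma \ref{lem:high}(4),
\begin{equation}\label{Xj}
X_j\lesssim X_{j-1}+t^{-1/2}Y_{j-1}+A+\delta\cD_H .
\end{equation}
In particular, for small $\delta$,
\begin{equation}\label{equiv}
\cE_H\lesssim A+\sum_{j=0}^NY_j,\qquad \cD_H\lesssim A+X_0+t^{-1/2}\sum_{j=0}^NY_j .
\end{equation}
Next we estimate \eqref{ind} and \eqref{Vt} as transport equations. The transport terms drop out, since $v\in\cH$. By Lemma \ref{lem:high}(1) and (2),
\[
\frac{\dd}{\dd t}Y_j^2\leq Ct^{-1/2}Y_j(X_{j-1}+A+\delta\cD_H).
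\]
Together with \eqref{Xj}, this yields
\begin{equation}\label{Yj}
\frac{\dd}{\dd t}Y_j^2\leq t^{-1}Y_j^2+C\Big(X_0^2+t^{-1}\sum_{i<j}Y_i^2+A^2+\delta\cD_H^2\Big).
\end{equation}

(3) Define
\[
\tilde\cE:=\tilde\cE_0+C_1A^2+\sum_{j=1}^N\vartheta_1^jY_j^2,\qquad Y^2:=c_0Y_0^2+\sum_{j=1}^N\vartheta_1^jY_j^2 .
\]
We choose $\vartheta_1$ small, $C_1$ large, and then $\delta$ small. By \eqref{E01} and \eqref{equiv}, $Y^2\leq2\tilde\cE$. By \eqref{E02}, \eqref{equiv} and \eqref{Yj},
\[
\frac{\dd}{\dd t}\tilde\cE\leq\Big(\frac3{2t}+\frac C{t^2}\Big)Y^2+CA^2\leq\Big(\frac3t+\frac C{t^2}\Big)\tilde\cE+CA^2 .
\]
Since $\tilde\cE(1)\lesssim A^2$, Gronwall's inequality gives $\tilde\cE\lesssim A^2t^3$. The proposition follows from \eqref{equiv}.
\end{proof}

\subsection{Stability estimate}

Propositions \ref{pro:low} and \ref{pro:high}, together with \eqref{A}, show that
\[
\delta\leq C\big(C(t_0)\varepsilon+\delta^2+\delta t_0^{-1/2}\big)
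\]
whenever $\delta\leq\delta_0$, where $\delta_0$ and $C$ are independent of $T$ and $t_0$. We fix $t_0$ so that $Ct_0^{-1/2}\leq1/4$, and decrease $\delta_0$ so that $C\delta_0\leq1/4$. Then $\delta\leq\delta_0$ implies $\delta\lesssim\varepsilon$.

The quantity $\delta$ is continuous in $T$, and it is $O(\varepsilon)$ for $T=2$ by \eqref{local}. Hence, for small $\varepsilon$, we have $\delta\lesssim\varepsilon$ on the whole interval of existence. The bound for $\cE_H$ prevents $\|(v,M)\|_{H^{10}}$ from blowing up in finite time, so the solution is global.

Since $v=V_0/t$, the bound for $\cE_L$ gives \eqref{main1}. Finally, \eqref{main2} follows from \eqref{mult} and \eqref{flow}, because $\|\nabla B\|_{L^\infty}\leq t^{1/2}\|B\|_{1,L^\infty}\lesssim\delta t^{-1/24+}$. This completes the proof of Theorem \ref{thm:1}. \qed

\section{Proof of Theorem \ref{thm:2}}\label{sec:6}

We first construct a growing mode, by a variational argument in the spirit of \cite{GT2,JJ}. For $\lambda>0$, let $\mathfrak a_\lambda=\lambda^2(\cdot,\cdot)_G+\lambda\Psi+\cW$ as before. Let $\Lambda$ be the supremum of those $\lambda$ for which $\mathfrak a_\lambda$ takes a negative value on $\cH$. We have $\Lambda>0$ because $\Xi>1$, and $\Lambda<\infty$ because $\cW(w,w)\geq-C\|w\|^2$.

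The form $\mathfrak a_\Lambda$ is non-negative but not coercive. It differs from a coercive form by the compact form $\cJ(D\cdot,\cdot)$. Hence its kernel contains some $w\neq0$. The form $\mathfrak a_\Lambda+(\cdot,\cdot)_G$ is coercive, so difference quotients along the torus action show that all derivatives of $w$ in $Z_1,Z_2$ lie in $H^1$. Repeated use of \eqref{stokes} then shows that $w$ is smooth. Thus $e^{\Lambda t}w$ is a smooth solution of \eqref{lin}.

Next let $\phi:=\chi(t)e^{\Lambda t}w$, where $\chi$ is smooth, vanishes for $t\leq1/4$ and equals one for $t\geq1/2$. Then $\phi$ solves \eqref{lin} with a smooth force $f$ supported in $[1/4,1/2]$. We solve the nonlinear problem on $[0,1]$ with the force $\varepsilon f$, starting from the equilibrium. By \eqref{local}, the state at $t=1$ is admissible and has size $O(\varepsilon)$ in any given Sobolev norm. The energy estimate for the difference gives $v=\varepsilon\phi_t+O(\varepsilon^2)$ in $L^2(0,1;H^1)$.

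We compare the nonlinear and linear energy identities. At $t=1$, they give
\begin{align*}
(v,v)_G+(M,M)_G-(\bar M,\bar M)_G&=2\int_0^1\Big(\varepsilon\int f\cdot v-\Psi(v,v)\Big)\dd t\\
&=\varepsilon^2e^{2\Lambda}\big(\Lambda^2(w,w)_G+\cW(w,w)\big)+O(\varepsilon^3)\\
&=-\varepsilon^2\Lambda e^{2\Lambda}\Psi(w,w)+O(\varepsilon^3).
\end{align*}
This is negative for small $\varepsilon$. Take the state at $t=1$ as initial data. The energy of a smooth solution of \eqref{mhd} does not increase, so $(M,M)_G$ stays below $(\bar M,\bar M)_G-c\varepsilon^2$. Hence $M$ cannot converge to $\bar M$ in $L^2$. \qed

\end{document}
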